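\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\T{{\mathbb T}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\s{{\mathfrak s}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
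\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[]{Int-amplified endomorphisms on klt projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective variety of klt type with an int-amplified endomorphism has an equivariant quasi-\'etale cover which is a toric bundle over an abelian variety. There is no restriction on the dimension, and the endomorphism need not be polarized.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Varieties are defined over $\C$ unless we reduce them modulo a prime. Following Meng \cite{Men}, we call a surjective endomorphism $f$ of a projective variety int-amplified when $f^*H-H$ is ample for some ample Cartier divisor $H$.

Matsuzawa and Yoshikawa \cite[Theorem 1.2]{MY} divided the normal projective surfaces with such an endomorphism into six classes. For the klt surfaces whose anticanonical divisor is not big, they obtained a quasi-\'etale cover which is abelian or ruled over an elliptic curve. They showed that the other klt surfaces are Mori dream spaces. In this paper we construct an explicit cover in all klt cases and in every dimension.

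We use the following terminology.

\begin{defn}\
\begin{enumerate}
\item A finite surjection of normal varieties is quasi-\'etale if it is \'etale in codimension one.
\item A normal variety $X$ is of klt type if $(X,\Delta)$ is klt for some $\Delta\ge0$.
\item A toric bundle over $A$ is a variety $(P\times F)/\T\to A$, where $F$ is a normal projective toric variety with torus $\T$ and $P\to A$ is a principal $\T$-bundle. Either of $A$ and $F$ may be a point.
\end{enumerate}
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a normal projective variety of klt type, and let $f\colon X\to X$ be an int-amplified endomorphism. Then there is a commutative diagram
\[
\xymatrix{
X \ar[d]_{f} & Y \ar[l]_{h} \ar[r]^{\pi} \ar[d]^{f_Y} & A \ar[d]^{g}\\
X & Y \ar[l]^{h} \ar[r]_{\pi} & A
}
\]
where
\begin{itemize}
\item $h$ is a quasi-\'etale Galois cover;
\item $A$ is an abelian variety and $\pi$ is a toric bundle;
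\item $f_Y$ and $g$ are int-amplified.
\end{itemize}
Moreover, the following hold.
\begin{enumerate}
\item If $X$ is of Fano type, then $Y$ is toric.
\item If $X$ is smooth, then $h$ is \'etale. If $X$ is also rationally connected, then $X$ is toric.
\end{enumerate}
\end{thm}

For surfaces no assumption on the singularities is needed.

\begin{cor}\label{cor:surf}
A normal projective surface with an int-amplified endomorphism has a quasi-\'etale Galois cover which is one of the following:
\begin{enumerate}
\item an abelian surface;
\item $\P(\O\oplus L)$ for a line bundle $L$ on an elliptic curve;
\item a toric surface;
\item a projective cone over an elliptic curve.
\end{enumerate}
\end{cor}

\begin{rmk}
For polarized endomorphisms, this structure was conjectured by Moraga, Y\'a\~nez and Yeong \cite{MYY}. Meng and Zhong asked for it in the int-amplified case (see \cite[Section 1]{JL}). The last assertion of the theorem answers \cite[Question 4.4]{Fak}. It includes the statement that $\P^n$ is the only Fano manifold of Picard number one with an endomorphism of degree greater than one.

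The closest earlier result is Yoshikawa's theorem \cite{Yos1} that a quasi-\'etale cover is of Fano type over its Albanese variety. Toric bundles were obtained when $f$ preserves a reduced log Calabi--Yau boundary \cite{MYY}, and when $X$ is smooth and $f$ is Galois \cite{JL}. For surfaces, Nakayama \cite{Nak1,Nak2} treated everything except log del Pezzo surfaces of Picard number one. Joshi \cite{Jos} and Totaro \cite{Tot} treated the canonical ones among these.
\end{rmk}

\begin{rmk}
The main step is to show that certain Cox rings are polynomial rings. We prove that their symmetric tensors form a finitely generated algebra. We then pass from tensors of negative degree to differential operators, and from these to derivations.

The proof relies on \cite{Yos1}, on Yoshikawa's eigenvaluations \cite{Yos2}, and on Losev's quantization of symplectic singularities \cite{Los}. Several ideas are borrowed. Traces of an endomorphism were used for vanishing theorems by Kawakami and Totaro \cite{KT}. The forms fixed by a Frobenius lifting were studied in \cite{AWZ}, and invariant webs in \cite{HN}. Derivations of negative degree characterize projective space in Wahl's theorem \cite{Wah}. As in \cite{JL}, we spread local triviality over $A$ by means of the endomorphism.
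\end{rmk}

\begin{rmk}
Theorem \ref{thm:main} is false without the klt assumption, and the cover $h$ cannot be omitted (Section \ref{sec:ex}). We do not describe the varieties of dimension at least three that are not of klt type.
\end{rmk}

\section{Notation and Terminology}

An open subset is big if its complement has codimension at least two. Differential forms and vector fields on a normal variety are those on its smooth locus. A subset $V$ is totally periodic under $f$ if $f^{-m}(V)=V$ for some $m>0$. If $f$ is finite and surjective, and a reduced divisor $D$ satisfies $f^{-1}(D)\subset D$, then the components of $D$ are totally periodic.

\begin{itemize}
\item $X^\circ$ is the smooth locus of $X$.
\item $R_f$ is the ramification divisor of $f$.
\item $a_{X,B}(v)$ is the log discrepancy of a divisorial valuation $v$, and $a_X=a_{X,0}$.
\item $\av_m$ is the average over the extensions $v'$ of a valuation $v$ through the $m$-th iterate of an endomorphism, weighted by local degrees. We normalize $v'$ so that it restricts to $v$.
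\item $\Fr$ is the Frobenius morphism and $\mathcal C$ is the Cartier operator.
\end{itemize}

\section{Preliminaries}

\subsection{}
We use the following facts from \cite[Theorem 1.1, Section 3, Lemma 4.1]{Men}. An endomorphism is int-amplified if and only if its eigenvalues on $N^1$ have modulus greater than one. This property descends along equivariant surjections and lifts along generically finite ones. An int-amplified endomorphism $g$ of an abelian variety has a fixed point, and no non-empty proper closed subset $V$ satisfies $g^{-1}(V)\subset V$ (see also \cite[Section 2]{JL}).

\begin{lem}\label{lem:qfac}
Let $f$ be a surjective endomorphism of a projective variety $X$ of klt type. Then an iterate of $f$ lifts to a small $\Q$-factorialization of $X$.
\end{lem}
\begin{proof}
By \cite{BCHM}, the projective small $\Q$-factorializations form a non-empty finite set. Since $f^*$ is bijective on the finite-dimensional space $\Cl(X)_\Q/\Pic(X)_\Q$, normalized pull-back by $f$ maps this set to itself. Take a periodic element.
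\end{proof}

\begin{thm}[{\cite[Theorem 1.3]{Yos1} and its proof}]\label{thm:yos1}
Let $X$ be a $\Q$-factorial klt projective variety with an int-amplified endomorphism $f$. Then an iterate of $f$ lifts to a quasi-\'etale cover whose Albanese morphism is a fibration with general fiber of Fano type.
\end{thm}

\begin{thm}[{\cite{Yos2}}]\label{thm:yos2}
Let $(X,B)$ be a projective klt pair and $f$ a $q$-polarized endomorphism with $f^*(K_X+B)\equiv q(K_X+B)$ and $R_{f,B}:=R_f+B-f^*B\ge0$. Put $B_m=\sum_{j=1}^m(\deg f)^{-j}f^j_*R_{f,B}$. Then one of the following holds.
\begin{enumerate}
\item There is $\epsilon>0$ such that $(X,B+(1+\epsilon)B_m)$ is klt for all $m$.
\item An iterate of $f$ lifts to a normal projective birational model of $X$ and has a totally invariant prime divisor there.
\end{enumerate}
\end{thm}

In \cite{Yos2} (see the summary in its Section 1), the divisor in (2) is constructed over any component of the non-klt locus of the current $\lim B_m$. If that locus is empty, (1) follows from strong openness \cite{GZ} on a log resolution.

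\subsection{}
We now define the rings to be studied.

\begin{defn}
A cone is an affine variety $Z=\Spec R$ with a faithful action of a torus $\T$, that is, a grading $R=\bigoplus_{\mu\in M}R_\mu$ by the character lattice $M$, such that
\begin{itemize}
\item $R_0=\C$, and some linear form $M\to\Z$ is positive on all non-zero weights of $R$;
\item $R$ is factorial, $Z$ is klt, and $Z^\circ$ is simply connected.
\end{itemize}
A polarized cone is a cone with a finite endomorphism $\phi$ such that $\phi^*R_\mu\subset R_{q\mu}$ for an integer $q\ge2$.
\end{defn}

\begin{thm}\label{thm:cone}
The coordinate ring of a polarized cone is a polynomial ring.
\end{thm}

This is proved in Sections \ref{sec:div}--\ref{sec:der}. We put $N=\dim Z$. We fix a primitive linear form as above and call the resulting $\Z$-grading the degree. Let $\omega$ be a homogeneous generator of the canonical module and $\kappa$ its weight. Define $J_m$ by $\phi^{m*}\omega=J_m\omega$. It has weight $(q^m-1)\kappa$.

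A non-zero cocharacter $\lambda$ which is non-negative on the weights of $R$ defines a valuation of log discrepancy $\lambda(\kappa)$. Hence $\kappa$ lies in the interior of the weight cone. By the usual lower bound for log canonical thresholds on a projective klt pair, there is $C$ such that
\begin{equation}\label{eq:alpha}
v(r)\le C\deg(r)\,a_Z(v)
\end{equation}
for all homogeneous $r\ne0$ and all divisorial $v$ centered on $Z$.

\begin{lem}\label{lem:forms}
On a klt affine variety with a positive grading, every $1$-form of degree zero vanishes.
\end{lem}
\begin{proof}
The action extends to $\mathbb A^1\times Z\to Z$. Pull back the form by this morphism \cite{Keb}. Its restriction to $\{s\}\times Z^\circ$ is independent of $s\neq0$, and it vanishes for $s=0$.
\end{proof}

\begin{lem}\label{lem:rees}
Let $Z$ be a cone and $v$ an invariant divisorial valuation centered on $Z$, with value group $\Z$. Put
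\[
\mathcal R=\bigoplus_{j\in\Z}\{r\in R\mid v(r)\ge j\}\,t^{-j}.
\]
\begin{enumerate}
\item If $a_{Z,\Delta}(v)<1$ for a klt pair $(Z,\Delta)$, then $\Spec\mathcal R$ is a cone for $\T\times\G_m$, and $t$ is prime.
\item If $v$ is the only lc place of an lc pair $(Z,\Delta)$, then the same holds, and $\Spec\mathcal R/(t)$ is klt.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \cite[Corollary 1.4.3]{BCHM}, $v$ is extracted by a morphism of Fano type. So $\mathcal R$ is finitely generated. Let $\mathcal Z=\Spec\mathcal R$ and $\mathcal Z_0=\{t=0\}$. The element $t$ is prime and $\mathcal Z\setminus\mathcal Z_0=Z\times\G_m$. Hence $\mathcal R$ is factorial and $\mathcal Z^\circ$ is simply connected. Giving $t$ a small positive degree makes the grading positive. For small $\eta>0$, the crepant pull-back of the klt pair $(Z\times\mathbb A^1,\Delta+(1-\eta)\{t=0\})$ has coefficient $1-a_{Z,\Delta}(v)-\eta>0$ along $\mathcal Z_0$. So $\mathcal Z$ is klt.

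(2) Part (1) applies to $(1-\eta)\Delta$. The crepant pull-back of $(Z\times\mathbb A^1,\Delta+\{t=0\})$ is $(\mathcal Z,\Delta'+\mathcal Z_0)$, where $\Delta'$ is the strict transform. Its lc places are the monomial valuations $av+b\ord_t$ with $a\ge b\ge 0$. They are positive on $\Delta'$ unless $a=b$. Thus $(\mathcal Z,\mathcal Z_0)$ is plt.
\end{proof}

\subsection{}
By a general reduction we mean a general geometric closed fiber, over $k=\overline{\F}_p$, of a model of finitely many given objects. Fixed finitely generated modules commute with it. We keep the same letters for the reduced objects. A general reduction of a cone has the following properties.

\begin{itemize}
\item[(R1)] $R$ is strongly $F$-regular. For $c\ne0$ fixed in advance, some $R$-linear map $\Fr_*R\to R$ sends $c$ to $1$.
\item[(R2)] $R$ is factorial.
\item[(R3)] Every connected graded quasi-\'etale cover of $Z$ is trivial.
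\end{itemize}

For (R1), apply \cite{Tak} to the klt pair $(Z,\epsilon\dv c)$. For (R2), note that $\Proj R[z]$ is of Fano type. A smooth compactification of $Z^\circ$ therefore has $H^1(\O)=H^2(\O)=0$, and line bundles lift from its reduction. For (R3), the Galois group has order prime to $p$ by \cite[Theorem A]{CST}, and the prime-to-$p$ fundamental group of $Z^\circ$ is preserved by specialization \cite[XIII]{SGA}.

\begin{prop}\label{prop:xi}
On a general reduction of a polarized cone there is a $p$-linear map $\xi\colon\Omega_{Z^\circ}\to\Omega_{Z^\circ}$ which multiplies weights by $p$, takes values in closed forms, and satisfies $\mathcal C\circ\xi=\mathrm{id}$. If $x$ is homogeneous and $\phi^*x=x^q$, we may require $\xi(d\log x)=d\log x$.
\end{prop}
\begin{proof}
{\bf Step 1.} We show that for homogeneous $c\ne0$ there are $m$ and an $R$-linear $\psi\colon\phi^m_*R\to R$ with $\psi(c)=1$. This is the small order argument of \cite{HH}.

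Compose generators of $\Hom_R(\phi_*R,R)$. This gives $C$, independent of $m$, such that every homogeneous $s\ne0$ is sent by some $\psi_1\colon\phi^m_*R\to R$ to a non-zero homogeneous element of degree at most $q^{-m}\deg s+C$. By (R1), there is $e$ such that every non-zero homogeneous element of degree at most $C+1$ is sent to $1$ by some $\psi_2\colon\Fr^e_*R\to R$. Take $q^m\ge p^e\deg c$ and $s=c^{p^e}$. Put $\psi(r)=\psi_2\psi_1(r^{p^e})$.

{\bf Step 2.} The model lifts $R$ and $\phi$ to $R_2$ over $W_2(k)$. For a suitable homogeneous $c$, the ring $R_2[1/c]$ is smooth over $W_2(k)[x]$. So it has a Frobenius lifting $r\mapsto r^p+p\delta(r)$ with $\delta(x)=0$. After replacing $c$ by a power, $\delta(R_2)\subset c^{-1}R$. Put
\[
\delta'(r)=\psi\bigl(c\,\delta(\phi^{m*}r)\bigr).
\]
Since $\psi$ is linear and $\psi(c)=1$, the map $\delta'$ obeys the same sum and product rules as $\delta$. Thus $r\mapsto r^p+p\delta'(r)$ is a Frobenius lifting of $R_2$ sending $x$ to $x^p$. Divide its differential by $p$, and take the homogeneous component that multiplies weights by $p$.
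\end{proof}

The exterior powers of $\xi$ also split $\mathcal C$. In particular $\xi\colon\Fr^*\Omega\to\Omega$ is generically bijective. Recall that the fixed elements of a $p$-linear endomorphism of a vector bundle form an \'etale group scheme. Where the linearized map is bijective, this group scheme is finite and spans the bundle.

\section{Totally invariant divisors on cones}\label{sec:div}

\begin{prop}\label{prop:split}
Let $Z=\Spec R$ be a polarized cone and $x$ a homogeneous prime element with $\phi^*x=x^q$. Then $R=R'[x]$ is a polynomial ring in $x$ over a subring $R'$.
\end{prop}
\begin{proof}
Put $D=\{x=0\}$. On a general reduction, $\xi$ acts on $\Omega(\log D)$. Write $\xi(\omega/x)=s\,\omega/x$ with $s\in R$.

{\bf Step 1.} Let $v=\ord_E$ be a divisorial valuation over $Z$ and $a=a_{Z,D}(v)$. Since $\mathcal C(s\omega/x)=\omega/x$, we have $a\ge(a+v(s))/p$. So $(Z,D)$ is lc, and $v(s)=0$ if $a=0$.

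Suppose $a=0$. We claim that $\xi$ preserves $\Omega(\log E)$ at the generic point of $E$. Since $s$ is a unit at the center of $v$, the sheaf $\Omega(\log D)$ has a basis of fixed forms on a quasi-\'etale cover of the strict henselization there. This cover has degree prime to $p$ by \cite[Theorem A]{CST}. The fixed forms are fixed by $\mathcal C$, so they are of the form $d\log u$. Hence they lie in the pull-back of $\Omega(\log E)$. Their wedge product is a unit times $\omega/x$, so they form a basis of it. This proves the claim.

{\bf Step 2.} By tie-breaking on an equivariant log resolution, some invariant lc place $v$ of $(Z,D)$ is the only lc place of another lc pair. Form $\mathcal R$ as in Lemma \ref{lem:rees}(2), and put $x'=xt^{-v(x)}$. We construct $\partial\in\Der(\mathcal R)$ with $\partial t=1$ and $\partial x'=0$.

Since $x'$ is not constant on $\mathcal Z_0$, there is $\delta\in\Der(\mathcal R)$ with $\delta x'=0$ and $\delta t\notin(t)$. Pass to a general reduction, and extend $\xi$ by $\xi(d\log t)=d\log t$. By Step 1 it preserves $\Omega_{\mathcal Z}(\log\mathcal Z_0)$. It raises residues to the $p$-th power, so it preserves regular forms.

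Let $\Phi^e$ generate $\Hom(\Fr^e_*\mathcal R,\mathcal R)$. Then $\Phi^e(t^{p^e-1}\,\cdot\,)$ induces the corresponding generator for the strongly $F$-regular ring $\mathcal R/(t)$. Hence $\Phi^e(b\,t^{p^e-1}\delta t)\equiv1\pmod t$ for some $e$ and $b$. The derivation
\[
r\longmapsto\Phi^e\bigl(b\,\langle\delta,\xi^e(dr)\rangle\bigr)
\]
kills $x'$ and sends $t$ to $1$ modulo $t$. So the homogeneous ideal $\{\partial t\mid\partial x'=0\}$ is the unit ideal on a general reduction, and hence over $\C$.

Take $\partial$ homogeneous. It has negative degree, so it is locally nilpotent and $\mathcal R=(\ker\partial)[t]$. Setting $t=1$ gives a new grading $R=\bigoplus_{j\ge0}R^{(j)}$. It is compatible with the degree, it defines $v$, and $x$ is homogeneous for it. Since $a_Z(v)=v(x)$, the form $\omega/x$ has weight zero for this grading.

{\bf Step 3.} Let $V=\Spec R^{(0)}$. A factor of a non-zero element of $R^{(0)}$ lies in $R^{(0)}$. So $R^{(0)}$ is factorial, and every vertical prime divisor of $Z\to V$ is the reduced pull-back of a prime divisor. Thus $Z\to V$ is smooth on a big open subset. By Lemma \ref{lem:forms} for general fibers, there is no non-zero relative $1$-form of weight zero.

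Pass to a general reduction and take $\xi$ homogeneous for both gradings. For $h\in R^{(0)}$, the form $\xi(dh)$ has weight zero, so it vanishes as a relative form. Hence $\xi$ acts on $\mathcal G=\Omega_{Z/V}(\log D)$. The generator of $\det\mathcal G$ has weight zero, so the determinant of $\xi$ on $\mathcal G$ lies in $R^{(0)}$.

This determinant vanishes on no vertical divisor. Indeed, on the smooth locus of $Z\setminus D\to V$, the map $\xi$ represents the relative inverse Cartier isomorphism. So it sends a relative volume form to a generator of the top relative de Rham cohomology sheaf, and such a generator is not divisible by a non-unit of $\O_V$.

Thus the determinant is a unit. By (R3), $\mathcal G$ has a basis of fixed forms, and they have weight zero. Their residues along $D$ lie in $\F_p$, and no non-trivial combination has residue zero. So $\mathcal G$ has rank one. If $y$ is a homogeneous prime of positive weight, some $y^i/x^j$ is therefore algebraic over $\C(V)$. This forces $y$ to be associate to $x$. Hence $R=R^{(0)}[x]$.
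\end{proof}

For a polarized cone, put $n=N-\dim\T$. Fix a general character $\chi$ in the interior of the weight cone. Let $Z^{ss}$ be its semistable locus and $X=Z^{ss}/\T$ the geometric quotient, a projective variety of dimension $n$.

\begin{prop}\label{prop:reduce}
It suffices to prove Theorem \ref{thm:cone} when $n\ge1$ and the following hold.
\begin{itemize}
\item[(H1)] No $\T$-invariant prime divisor of $Z$ is totally periodic.
\item[(H2)] There is $\epsilon>0$ such that $\av_m a_Z(v')\ge\epsilon\,a_Z(v)$ for all $m$ and all invariant divisorial $v$ centered on $Z^{ss}$.
\end{itemize}
\end{prop}
\begin{proof}
We use induction on $(n,N)$, ordered lexicographically. If $n=0$, then $Z$ is a factorial toric variety with a fixed point, hence an affine space. If (H1) fails, we may assume $\phi^*x=x^q$ for a prime $x$. By Proposition \ref{prop:split}, $R/(x)\simeq R'$ defines a polarized cone, and induction applies.

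Let $B$ be the branch boundary of $Z^{ss}\to X$. Then $(X,B)$ is klt, and $a_Z(v)=a_{X,B}(v|_{\C(X)})$ for $v$ as in (H2). The map $\phi$ induces an endomorphism $f$ of $X$ which acts on $\Cl(X)_\Q$ by $q$. The divisor $R_{f,B}$ pulls back to $R_\phi$. Since
\begin{equation}\label{eq:ram}
a_Z(v)=a_Z(v')+v'(J_m),
\end{equation}
we have $\av_m a_Z(v')=a_{X,B+B_m}(v)$. So case (1) of Theorem \ref{thm:yos2} gives (H2).

In case (2), the lifted map is polarized with the same multiplier \cite[Proposition 1.1]{MZ}. After iteration we obtain an invariant divisorial valuation $v$ centered on $Z^{ss}$ whose only extension through $\phi$ is $v/q$. By \eqref{eq:ram}, the pair $(Z,q^{-Nm}\phi^m_*R_{\phi^m})$ is klt, and its log discrepancy at $v$ is $q^{-m}a_Z(v)$. So Lemma \ref{lem:rees}(1) applies.

Extend $\phi$ to $\mathcal R$ by $t\mapsto t^q$. The extension is finite because $v$ has only one extension. Proposition \ref{prop:split} gives $\mathcal R=R'[t]$. Therefore
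\[
R\simeq\mathcal R/(t-1)\simeq\mathcal R/(t).
\]
The last ring defines a polarized cone. Its field of invariant functions is the residue field of $v|_{\C(X)}$, which has transcendence degree $n-1$. So induction applies.
\end{proof}

\section{Symmetric tensors on polarized cones}\label{sec:ten}

In this section and the next we assume $n\ge1$, (H1) and (H2). By (H1), $Z^{ss}$ is a big open subset. Put
\[
S=H^0(T^*Z^\circ,\O)=\bigoplus_i H^0(Z^\circ,\Sym^iT_Z).
\]
We call its elements tensors, and $i$ their order. The group $\T\times\G_m$ acts on $T^*Z^\circ$. The words homogeneous and invariant refer to this action. Let $W$ be a smooth projective model of the field of invariant functions, of dimension $d\ge2$. We replace it by higher models when needed.

Define $\Psi\colon T^*Z^\circ\dashrightarrow T^*Z^\circ$ by $\Psi(z,\phi^*\eta)=(\phi(z),\eta)$. It preserves the symplectic form. Pull-back of covectors is regular, so the norm of a tensor along $\Psi^m$ is a tensor. For a vector field $\delta$, the function $J_m\Psi^{m*}\delta$ is again a vector field.

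A system is a formal positive rational power of a finite set of homogeneous rational functions of the same order and weight. A system $\s$ defines a nef $\Q$-divisor class $[\s]$ on $W$. For a valuation $w$, we write $w(\s)$ for the minimum of $w$ on $\s$.

Choose homogeneous generators $\delta_i$ of $\Der(R)$, and replace $\chi$ by a large multiple. For sufficiently divisible $j$, take a basis of the span of the tensors $r\delta_i^j$ of weight $j\chi$, with $r\in R$. Let $\s$ be its $1/j$-th power. Then $\s$ has order one and weight $\chi$, and $[\s]$ is big. For invariant $w$ whose restriction to $\C(Z)$ is centered on $Z^{ss}$, we have $w(\s)=\min_i w(\delta_i)$. Hence
\begin{equation}\label{eq:J}
w(J_m)+w(\Psi^{m*}\s)\ge w(\s).
\end{equation}

\begin{prop}\label{prop:big}
There is a non-zero tensor whose weight is a negative multiple of $\chi$.
\end{prop}
\begin{proof}
Put $L_m=q^{-m}[\Psi^{m*}\s]$, and let $H$ be the class on $X$ defined by $\chi$. Choose $b$ with $b\chi-\kappa$ in the weight cone. By \eqref{eq:J}, the class $L_0+(q^m-1)(b+1)H-q^mL_m$ is effective. Since $L_0$ is big, there is $C$ such that every $CL_0-L_m$ is big.

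Let $\nu_l$ be the supremum of $(L_0+L)^d$ over the rational convex combinations $L$ of the $L_m$ with $m\ge l$. These numbers are finite and decrease to some $\nu>0$. For a large index choose an almost maximizing $L^-$. It involves only $m\le l$ for some $l$. Then choose an almost maximizing $L^+=\sum_{m>l}\lambda_mL_m$.

Put $D^\pm=L_0+L^\pm$. The volumes of $D^-$ and $D^+$ are as close to $\nu$ as we wish, and the volume of their midpoint exceeds $\nu$ by as little as we wish. By the Khovanskii--Teissier inequalities, all mixed intersection numbers of $D^-$ and $D^+$ are close to $\nu$.

Let $s$ be maximal with $D^--sD^+$ pseudo-effective, and put $e=(D^-)^{d-1}\cdot D^+$. Diskant's inequality \cite[Theorem F]{BFJ} says
\[
\Bigl(e^{\frac1{d-1}}-s\,\bigl((D^+)^d\bigr)^{\frac1{d-1}}\Bigr)^d\le e^{\frac d{d-1}}-(D^-)^d\bigl((D^+)^d\bigr)^{\frac1{d-1}}.
\]
So, given a small rational $\eta>0$, we may assume that $D^--(1-\eta)D^+$ is big.

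Let $\s^-$ and $\s^+$ be the products of powers of the $\Psi^{m*}\s$ that correspond to $D^-$ and $(1-\eta)D^+$. We get a rational power $\tau$ of a homogeneous function, of weight $2\eta\chi$, such that
\[
w(\tau)+w(\s^+)\ge w(\s^-)
\]
for all invariant $w$.

Apply this to the extensions through $\Psi^l$ of the invariant prime divisors of $T^*Z^\circ$. The right side is non-negative, since $\s^-$ involves only $m\le l$. So is the contribution of the factor $\s^{1-\eta}$ of $\s^+$, and we cancel that factor against $\s^-$. The other factors of $\s^+$ are pulled back by $\Psi^l$ from the systems $\Psi^{(m-l)*}\s$.

The common polar divisor of $\Psi^{j*}\s$ is exactly $\dv J_j$, since in codimension one $\phi^j$ has the form $(y_1,y_2,\dots)\mapsto(y_1^e,y_2,\dots)$. Hence the norm of $\tau$ along $\Psi^l$ is divisible by the corresponding product of powers of the $J_{m-l}$. A power of the quotient is a tensor whose weight is a positive multiple of
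\[
2\eta\chi-(1-\eta)\sum_{m>l}\lambda_m(1-q^{l-m})\,\kappa .
\]
For small $\eta$, the negative of this weight is interior to the weight cone. Multiplying a power of the tensor by an element of $R$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:fg}
The algebra $S$ is finitely generated, and $\Spec S$ has symplectic singularities.
\end{prop}
\begin{proof}
For an invariant divisorial valuation $w$, let $a(w)$ be its log discrepancy with respect to the symplectic volume form. Let $v$ and $\bar w$ be its restrictions to $\C(Z)$ and $\C(W)$. We fix $W$ so that it maps to $X$ and resolves $\s$. The constants below do not depend on $w$ or $m$.

{\bf Step 1.} Assume that $v$ is centered on $Z^{ss}$. The number $a(w)-Nw(\s)$ depends only on $\bar w$. It is the log discrepancy of $\bar w$ for a fixed $\Q$-divisor on $W$. This divisor is vertical over $X$, if we take $W$ to be the projectivized bundle over an open subset of $X$. Also, $a_W(\bar w)$ is at least $a_Z(v)$ minus the value of $\bar w$ on a vertical Jacobian ideal. So, for a suitable homogeneous $c\ne0$ in $R$,
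\begin{equation}\label{eq:a0}
a(w)-Nw(\s)\ge\max\{a_W(\bar w),a_Z(v)\}-v(c).
\end{equation}

Let $\s_m$ be the system formed by the norms along $\Psi^m$ of the linear combinations of members of $\s$, normalized to order one. It has weight $q^{-m}\chi$, and $w(\s_m)=\av_m w'(\s)$. We have $a(w')=a(w)$. So \eqref{eq:a0}, (H2), and \eqref{eq:alpha} for the norm of $c$ give
\[
a(w)-Nw(\s_m)\ge(\epsilon-Cq^{-m})\,a_Z(v).
\]
By \eqref{eq:J} and \eqref{eq:ram}, we have $w(\s_m)\le w(\s)+a_Z(v)$. Hence also
\[
a(w)-Nw(\s_m)\ge a_W(\bar w)-Ca_Z(v).
\]
Combining the two, there is $\epsilon'>0$ such that for all large $m$
\[
a(w)-Nw(\s_m)\ge\epsilon'\bigl(a_W(\bar w)+a_Z(v)\bigr).
\]

Let $\sigma$ be the tensor of Proposition \ref{prop:big}, normalized to order one, and let $-b\chi$ be its weight. The difference $w(\sigma)-w(\s)$ is the value of $\bar w$ on a fixed divisor. So
\[
a(w)-Nw(\sigma)\ge-C\bigl(a_W(\bar w)+a_Z(v)\bigr).
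\]
Put $\eta=1/(1+bq^m)$ and $\mathfrak t=\s_m^{1-\eta}\sigma^\eta$. This system has order one and weight zero. For large $m$ we obtain
\begin{equation}\label{eq:klt}
a(w)>Nw(\mathfrak t)\qquad\text{whenever $\bar w$ is non-trivial.}
\end{equation}
Twisting $w$ by a cocharacter of $\T$ changes neither side. Since $X$ is proper, \eqref{eq:klt} therefore holds without the assumption on the center of $v$.

{\bf Step 2.} Let $S'\subset S$ be generated by $R$, the $\delta_i$, and integral powers of $\sigma$ and $\mathfrak t$. Suppose that $w$ is non-trivial and non-negative on $S'$. We claim that $a(w)>0$. By \eqref{eq:klt} we may assume that $\bar w$ is trivial. Then $w$ is given by a cocharacter $(\lambda,s)$ of $\T\times\G_m$, and $a(w)=Ns=Nw(\mathfrak t)\ge0$. If $s=0$, then $\lambda$ is non-negative on the weight cone and on $-\chi$. So $\lambda=0$, which is absurd.

Take an equivariant log resolution $\widetilde{\mathcal M}\to\Spec S'$ which is an isomorphism over $T^*Z^\circ$. Let $\Sigma$ be the complementary divisor. By the claim, the volume form is regular on $\widetilde{\mathcal M}$. So $K+\frac12\Sigma$ is represented by an effective divisor with support $\Sigma$.

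On the relative log canonical model \cite{BCHM}, the image of this divisor is relatively ample. Its complement is affine and klt, and contains $T^*Z^\circ$ as a big open subset. So the complement is $\Spec S$. It has rational Gorenstein singularities, which are symplectic by \cite[Theorem 6]{Nam}.
\end{proof}

\begin{lem}\label{lem:symbol}
Every tensor of a given order and degree is the symbol of a differential operator on $R$ of that order and degree.
\end{lem}
\begin{proof}
For large $j$, the grading $\deg+j\cdot\mathrm{order}$ of $S$ is positive, and the Poisson bracket has degree $-j$. So $\Spec S$ is a conical symplectic singularity. Let $\mathcal D$ be its filtered quantization with parameter zero \cite[Theorem 3.4]{Los}. It is even: it has a filtered anti-automorphism which acts on the $i$-th graded piece by $\zeta^i$, where $\zeta^j=-1$ \cite[Section 5]{LMM}.

The $\G_m$-action given by the degree is Hamiltonian. So its elements lift to filtered automorphisms, by exponentiating an inner derivation. Consider the algebraic group of filtered automorphisms and anti-automorphisms of $\mathcal D$ that induce on $S$ an element of $\G_m\times\langle(-1)^{\mathrm{order}}\rangle$. It surjects onto this group with unipotent kernel. A Levi subgroup gives $\mathcal D$ a grading by degree, a filtration by order with associated graded $S$, and an anti-involution which induces $(-1)^{\mathrm{order}}$.

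For $\delta\in\Der(R)$, let $\hat\delta$ be its unique anti-invariant lift. Then $\widehat{r\delta}=r\hat\delta+\frac12\delta(r)$. Hence $\delta\mapsto\hat\delta-\frac12(L_\delta\omega)/\omega$ is $R$-linear and preserves brackets. It identifies the localization of $\mathcal D$ on $Z^\circ$ with the sheaf of differential operators.
\end{proof}

\section{Derivations of negative degree}\label{sec:der}

\subsection{}
We first work on a general reduction and use only the degree grading. Let $K_0$ be the field of rational functions of degree zero and $\overline K$ its separable closure. A finite extension of $K_0$ in $\overline K$ defines a normal graded cover of $Z$. In this subsection, a divisor is a reduced homogeneous divisor on such a cover, identified with its inverse images.

We call a divisor $P$ big if some non-zero homogeneous function of negative degree has poles only along $P$. Taking norms shows that this does not depend on the cover. Write $P'\preceq P$ if $P'\subset P\cup\{u=0\}$ for some non-zero $u\in\overline K$ with poles only along $P$. If $P'$ is big, then so is $P$.

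We consider $1$-forms and vector fields of degree zero over $\overline K$. Their zeros and poles are measured in the pull-backs of $\Omega_{Z^\circ}$ and $T_{Z^\circ}$. The forms fixed by $\xi$ are an $N$-dimensional $\F_p$-space. We call the elements of its dual fixed vectors. The coordinates of a fixed vector satisfy equations $u_i^p=\sum a_{ij}u_j$, so fixed vectors have no poles.

Let $P_\theta$ be the polar divisor of a fixed form $\theta$, and let $D$ be a prime divisor. By Hensel's lemma, the fixed forms regular along $D$ are invariant under inertia and correspond bijectively to the fixed forms modulo $D$. Counting dimensions gives
\begin{equation}\label{eq:dual}
D\subset P_\theta\iff\langle\partial,\theta\rangle\ne0\text{ for a fixed vector $\partial$ vanishing on $D$.}
\end{equation}

\begin{prop}\label{prop:web}
For every fixed form $\theta\ne0$, the divisor $P_\theta$ is big.
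\end{prop}
\begin{proof}
{\bf Step 1.} Let $U(P)$ be the $\overline K$-span of the forms with poles only along $P$. It is monotone for $\preceq$. It is stable under $\xi$, so it is spanned by fixed forms. Hence only finitely many subspaces occur.

Every fixed $\theta\in U(P)$ satisfies $P_\theta\preceq P$. Indeed, express a basis with poles along $P$ in terms of a fixed basis. The coefficients are values of fixed vectors, so they have poles only along $P$. Now use Cramer's rule.

Extend $\phi^*$ to an automorphism of $\overline K$. Then $\phi^*U(P)\subset U(\phi^{-1}P)$. Taking norms shows that $\phi^{-1}P$ is not big if $P$ is not big.

{\bf Step 2.} Suppose the proposition is false. Among the $U(P)$ with $P$ not big, consider those of maximal dimension. They are non-zero, and both $\phi^*$ and the Galois group permute them. Let $\mathcal U$ be the set of their minimal non-zero intersections. After iteration, $\phi^*$ fixes all these subspaces.

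For such a subspace $U$, let $P_U$ be the union of the polar divisors of its fixed forms. It is not big. If $U$ has maximal dimension, then $U(\phi^{-m}P_U)=U$, so $P_U\preceq\phi^{-m}P_U$. Taking intersections, we get
\begin{equation}\label{eq:U}
U\bigl(P_U\cup\phi^{-1}P_U\cup\dots\cup\phi^{-m}P_U\bigr)=U\qquad(U\in\mathcal U,\ m\ge0).
\end{equation}

{\bf Step 3.} We show that inertia groups fix each $U_1\in\mathcal U$. Suppose an element of inertia at $D$ sends $U_1$ to $U_2\ne U_1$. Then $U_1\cap U_2=0$ and $D\subset P_{U_1}\cap P_{U_2}$. Let $Z_i$ be the cover defined by the field of definition of $U_i$, and $\widetilde Z$ their compositum. The map $\phi$ lifts to all three. The cover $Z_i\to Z$ is unramified at the divisors outside $P_{U_i}$. We regard $D$ as a divisor on $\widetilde Z$.

Assume first that the $\phi^{-j}D$ have infinitely many components in total. The group $\Cl(\widetilde Z/\G_m)$ of the projective quotient has finite rank, because $k=\overline\F_p$. So there is a non-constant function $u$ of degree zero with divisor supported on $D\cup\dots\cup\phi^{-m}D$. Extracting $p$-th roots, we may assume $du\ne0$. The form $du$ is a combination of the differentials of the coefficients of the minimal polynomial of $u$ over $Z_i$. These differentials have poles only along $\bigcup_{j\le m}\phi^{-j}P_{U_i}$. By \eqref{eq:U}, $du\in U_1\cap U_2$, a contradiction.

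So we may assume $\phi^*D=qD$. Let $D_0\subset Z$ be the image of $D$. Along $D_0$ the map $\phi$ is tamely ramified. So $\phi^*$ sends a basis of $\Lambda=\Omega_Z(\log D_0)\otimes\O_{\widetilde Z,D}$ to a basis. The $U_i$ define distinct $\O_{\widetilde Z,D}$-points of the Grassmannian of $\Lambda$. They are conjugate under inertia, so they agree to a finite positive order. But $\phi^*$ fixes both points and multiplies this order by $q$. This is again a contradiction.

{\bf Step 4.} By (R3), $U_1$ is defined over $K_0$. So $P_{U_1}$ is a divisor on $Z$. It is not big, so it is empty by (R2). The fixed forms of $U_1$ are thus regular, and they are defined on $Z$ by (R3). This contradicts Lemma \ref{lem:forms}.
\end{proof}

\subsection{}
We return to characteristic zero.

\begin{lem}\label{lem:ops}
There are homogeneous differential operators $P_1,\dots,P_r$ on $R$ of negative degree, and a dense open subset $Z'\subset Z^\circ$, such that the symbols of the $P_i$ have no common zero in $T^*Z'$ outside the zero section.
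\end{lem}
\begin{proof}
By Lemma \ref{lem:symbol}, it suffices to find tensors with this property. By Proposition \ref{prop:fg}, $S$ commutes with general reduction. So we may work on a general reduction.

Let $\eta\ne0$ be a covector at a general point of a cover on which all fixed vectors are defined. The fixed vectors that kill $\eta$ form a proper subspace. So they all kill some fixed form $\theta\ne0$. By \eqref{eq:dual}, for each component $D$ of $P_\theta$ there is a fixed vector $\partial_D$ which vanishes on $D$ and not at $\eta$.

By Proposition \ref{prop:web}, take $u$ of negative degree with poles along $P_\theta$. For large $j$, the tensor $u\prod_D\partial_D^j$ is regular on the cover, has negative degree, and does not vanish at $\eta$. So some non-leading coefficient of its characteristic polynomial over $S$ does not vanish at $\eta$. There are finitely many $\theta$, so one open subset works for all $\eta$.
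\end{proof}

\begin{lem}\label{lem:sol}
Let $s$ be a holomorphic germ at a point of $Z^\circ$ which is killed by all operators of sufficiently negative degree. Then $s\in R$.
\end{lem}
\begin{proof}
Call such germs solutions. They are stable under analytic continuation, under $\T$, and under $\Der(R)$.

They are also stable under $\phi^*$. Indeed, let $\psi_i$ be homogeneous generators of $\Hom_R(\phi_*R,R)$. For an operator $P$, the composite $P\circ\phi^*$ is a combination of the $\phi^*\circ(\psi_iP\phi^*)$ with rational coefficients. The operator $\psi_iP\phi^*$ has degree $(\deg P)/q+O(1)$.

A solution is killed by powers of the $P_i$. On $Z'$ these equations define a connection of finite rank. So solutions continue along all paths in $Z'$.

Let $D$ be the union of the prime divisors at whose general points some branch of some solution is not holomorphic. It is invariant and lies in $Z\setminus Z'$. Suppose that $D_1\not\subset D$ is a prime divisor. Near a general point of $\phi(D_1)$, every solution becomes holomorphic after pull-back, so it is a bounded Puiseux series. The same holds for all its derivatives, so it is holomorphic. Thus $\phi^{-1}D\subset D$, and $D$ is empty by (H1).

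Since $Z^\circ$ is simply connected, $s$ extends to a holomorphic function on $Z$. Its translates under $\T$ span a finite-dimensional space. So $s\in R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We may assume the conditions of Proposition \ref{prop:reduce}. Let $K$ be the function field of $Z$. Let $E$ be the quotient of $\Der(R)\otimes K$ by the span of the derivations of negative degree, and let $E_j\subset E$ be the image of $\Der(R)_j$. Thus $E_j=0$ for $j<0$. We prove that $E=0$.

Choose $C>0$ such that $\Der(R)$ has generators and relations in degrees at most $C$. Let $I$ be the left ideal of operators with coefficients in $K$ generated by those of degree less than $-C$. By Lemmas \ref{lem:ops} and \ref{lem:sol}, it defines a connection of finite rank with a basis of homogeneous solutions $s_i\in R$. Their span contains $R_{\le C}$. Hence there are homogeneous operators $Q_i$ with coefficients in $K$ such that
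\[
Q_is_j=\delta_{ij},\qquad 1-\sum s_iQ_i\in I,\qquad \delta Q_i\in I\quad(\delta\in\Der(R)).
\]
Choose a homogeneous $c\ne0$ such that the $cQ_i$ are regular. Pass to a general reduction on which these identities hold.

The bundle $\Fr^*T_{Z^\circ}$ has its canonical connection. Let $G$ be the image of $H^0(Z^\circ,\Fr^*T_Z)$ in $\Fr^*E$. It is graded, bounded below, and stable under the reduced operators. Suppose that a homogeneous $u\in G$ is killed by $I$. Then the $Q_iu$ are horizontal, so
\begin{equation}\label{eq:desc}
u=\sum s_i\otimes e_i,\qquad e_i\in E,
\end{equation}
and this expression is unique. We have $c\otimes e_i=cQ_iu\in G$. Applying the map of (R1), we get $e_i\in E_j$ with $pj=\deg u-\deg s_i$.

An element of lowest degree in $G$ is killed by $I$. So \eqref{eq:desc} shows that $G$ has no non-zero element of negative degree.

The transpose of $\xi$ gives a degree-preserving map $\Der(R)\to G$, whose image spans $\Fr^*E$. If $\deg\delta\le C$, then the image $u$ of $\delta$ is killed by $I$. Since $p$ is large, all $e_i$ in \eqref{eq:desc} lie in $E_0$. By uniqueness, $\delta\mapsto\sum s_i\otimes e_i$ is $R$-linear in degrees at most $C$. It therefore defines a homomorphism $\Der(R)\to R\otimes_kE_0$ of degree zero. This homomorphism vanishes by Lemma \ref{lem:forms}. Hence $E=0$.

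Over $\C$, the derivations of negative degree form a finite-dimensional nilpotent Lie algebra which acts locally nilpotently. Since $E=0$, the corresponding unipotent group has an open orbit on $Z$. Orbits of unipotent groups on affine varieties are closed. So $Z$ is smooth, and the positively graded ring $R$ is a polynomial ring.
\end{proof}

\section{Int-amplified endomorphisms on Fano type fibrations}

\begin{prop}\label{prop:fano}
Let $F$ be of Fano type with $F^\circ$ simply connected. If $F$ has an int-amplified endomorphism $f$, then $F$ is toric.
\end{prop}
\begin{proof}
The group $M=\Cl(F)$ is free. The Cox ring $R$ is finitely generated, factorial and klt \cite{BCHM,GOST}. Put $Z=\Spec R$. The group $\pi_1(Z^\circ)$ is a quotient of $\pi_1(\T)$. It has no finite cyclic quotient, since $R$ is factorial with constant units. So $Z$ is a cone.

The map $f$ induces a finite endomorphism $\phi$ with $\phi^*R_\mu\subset R_{\alpha\mu}$, where $\alpha=f^*$. For $z\in Z$, the orbit cone of $z$ is generated by the weights of the functions that do not vanish at $z$. There are finitely many orbit cones, and $\alpha^{-1}$ permutes them. After iteration, $\alpha$ fixes all their extremal rays.

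Then the weight cone is a direct sum of faces $\sigma_1,\dots,\sigma_r$, on which $\alpha$ acts by distinct integers $q_j$. We have $q_j\ge2$, by Lemma \ref{lem:qfac} and the eigenvalue criterion. Let $R^j=\bigoplus_{\mu\in\sigma_j}R_\mu$ and $Z_j=\Spec R^j$.

The ring $R^j$ is a retract of $R$, and it contains the factors of its non-zero elements. So it is factorial with rational singularities, hence klt. The map $Z\to Z_j$ has irreducible general fibers, and it maps no divisor into a subset of codimension two. So $Z_j^\circ$ is simply connected. By Theorem \ref{thm:cone}, each $Z_j$ is an affine space. It remains to show that $\rho\colon Z\to\prod Z_j$ is an isomorphism.

Every non-zero orbit cone meets some $\sigma_j\setminus\{0\}$. So $\rho^{-1}(0)=\{0\}$, and $\rho$ is finite.

Let $Y_i$ be the image of $Z$ in $Z_1\times\dots\times Z_i$, and put $k_i=\dim Y_i-\dim Y_{i-1}$. The components of the general fibers of $Y_i\to Y_{i-1}$ are graded subvarieties of $Z_i$, all of the same degree. So $\phi$ has degree $q_i^{k_i}$ on them, and $\deg\phi=\prod q_i^{k_i}$. Exchanging two adjacent factors preserves the sum of their exponents and all other exponents. Since the $q_i$ are distinct, it preserves the exponent of each $q_i$. Moving $Z_i$ to the first place gives $k_i=\dim Z_i$. So $\rho$ is surjective.

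A prime divisor of $Z$ defined by an element of some $R^j$ is the reduced pull-back of a divisor. So $\rho$ is unramified along it. The components of the pull-back of the ramification divisor of $\prod\phi|_{Z_j}$ are of this kind, and $\phi$ maps divisors of this kind to divisors of this kind. By the chain rule, $\phi^{-1}(R_\rho)\subset R_\rho$ as sets. A component of $R_\rho$ is therefore totally periodic. Its weight is then an eigenvector of $\alpha$, so its equation lies in some $R^j$. This shows that $R_\rho=0$.

By purity $\rho$ is \'etale, hence an isomorphism. So the Cox ring is a polynomial ring, and $F$ is toric.
\end{proof}

\begin{lem}\label{lem:skoda}
Let $F$ be of Fano type and $H$ ample. There is $l$ with the following property. If $h\colon F'\to F$ is a finite surjection from a normal variety, and $G\ge0$ is a Cartier divisor with $h^*H-lG$ ample, then $\O_F\to h_*\O_{F'}(G)$ splits.
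\end{lem}
\begin{proof}
We may assume that $H$ is a multiple of $-(K_F+\Delta)$ for a klt pair. Its section ring $R$, of dimension $N$, then carries a klt boundary $\Delta_R$. Take a non-zero section of some $jh^*H$ that vanishes on $jlG$. Let $c$ be a $jl$-th root of it, so $\deg c=1/l$.

Let $R'$ be a normal graded Galois extension of $R$ containing $c$ and the section ring of $h^*H$. Let $\mathfrak a\subset R'$ be generated by the $e$ conjugates of $c$. Suitable powers of their elementary symmetric functions generate an ideal $\mathfrak b\subset R$ in degree $e!/l$. The ideals $\mathfrak bR'$ and $\mathfrak a^{e!}$ have the same integral closure.

By \eqref{eq:alpha} for pairs, $(R,\Delta_R,\mathfrak b^{N/e!})$ is klt once $l$ is large, independently of $h$. By \cite[Theorem 8.1]{BST}, $1\in\Tr\mathcal J(R',\Delta',\mathfrak a^N)$, where $\Delta'$ is the crepant pull-back. By Skoda's theorem, this multiplier ideal lies in the product of $\mathfrak a$ and the inverse different. Conjugating the terms, we find $b$ in the inverse different with $\Tr(bc)=1$. The degree zero part of $u\mapsto\Tr(bcu)$ is the splitting.
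\end{proof}

In the next two propositions we consider a commutative diagram
\[
\xymatrix{
Y \ar[r]^{f} \ar[d]_{\pi} & Y \ar[d]^{\pi}\\
A \ar[r]_{g} & A
}
\]
where $Y$ is normal and projective, $f$ is int-amplified, $A$ is an abelian variety, and $\pi$ is a fibration with general fiber of Fano type. Put $\mathcal A=\pi_*T_Y$. The map $f^m$ induces a finite $A$-morphism $f_m\colon Y\to g^{m*}Y$. The normalized trace gives an $\O_A$-linear map
\[
\tau_m\colon\mathcal A\to g^{m*}\mathcal A,\qquad\delta\longmapsto(\deg f_m)^{-1}\Tr\circ\,\delta\circ f_m^*,
\]
which is compatible with the projections to $T_A$.

\begin{prop}\label{prop:trivial}
The morphism $\pi$ is an analytically locally trivial fiber bundle.
\end{prop}
\begin{proof}
Lift a basis of $H^0(T_A)$ to rational vector fields $\delta$ on $Y$. On the generic fiber, their poles are bounded by a Cartier divisor $G$. For large $m$, Lemma \ref{lem:skoda} gives a splitting $\psi\colon f_{m*}\O(G)\to\O$ over the generic point of $A$. The derivations $\psi\circ\delta\circ f_m^*$ are regular on the generic fiber and lift the same basis. So $\mathcal A\to T_A$ is generically surjective.

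By means of $\tau_1$, the support $V$ of its cokernel satisfies $g^{-1}(V)\subset V$. Hence $V$ is empty. The flows of local lifts trivialize $\pi$.
\end{proof}

\begin{prop}\label{prop:torus}
If the fiber $F$ of $\pi$ is toric, then $\pi$ becomes a toric bundle after base change by an isogeny.
\end{prop}
\begin{proof}
We may assume $a=\dim A>0$. Fix an ample class $H$ on $A$, and measure slopes by $H^{a-1}$.

{\bf Step 1.} Let $\mathcal A^{\ge0}$ be the part of non-negative slope in the Harder--Narasimhan filtration. We show that it surjects onto $T_A$.

With respect to $g^{m*}H$, the slopes of $g^{m*}(\mathcal A/\mathcal A^{\ge0})$ are at most $-c\deg g^m$ for some $c>0$. A fixed twist of $\mathcal A$ is globally generated. So the slopes of $\mathcal A$ are at least $-CH\cdot(g^{m*}H)^{a-1}$. This is $o(\deg g^m)$, because $g$ is int-amplified. Hence $\tau_m$ maps $\mathcal A$ into $g^{m*}\mathcal A^{\ge0}$ for large $m$, which proves the assertion. It holds for every $H$, so it also holds for $g^{m*}\mathcal A$ and after any isogeny.

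{\bf Step 2.} Put $G=\Aut^0(F)\times\Aut^0(F)$, and fix a large $m$. After base change by an isogeny, the pair of bundles $(Y,g^{m*}Y)$ is given by a principal $G$-bundle $E$. The morphism $f_m$ gives an equivariant map $\varphi\colon E\to\mathcal H$. Here $\mathcal H$ is the variety of finite morphisms $F\to F$ with the given action on $\Cl(F)$.

The variety $\mathcal H$ is affine. Indeed, the finite graded endomorphisms of the Cox ring of this type form the complement of a resultant hypersurface, and $\mathcal H$ is its quotient by a free torus action.

No stabilizer in $G$ of a point $h\in\mathcal H$ contains $\G_a$. Otherwise $h$ would map the closure of a general $\G_a$-orbit birationally onto the closure of another such orbit. These curves have bounded degree. For large $m$ this contradicts the fact that $f$ is int-amplified.

{\bf Step 3.} From now on we work over big open subsets of $A$. The Atiyah algebroid of $E$ is $\mathcal A\times_{T_A}g^{m*}\mathcal A$. Let $\mathcal P$ be its part of non-negative slope. It surjects onto $T_A$, by Step 1 and the map $(\mathrm{id},\tau_m)$. It is closed under brackets for reasons of slope. So it defines a $G$-invariant foliation on $E$.

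A minimal closed subvariety which is a union of leaves is a principal bundle $E_P$ under an algebraic subgroup $P\subset G$. After an isogeny, $P$ is connected. The kernel of $\mathcal P\to T_A$ is constant along the leaves, so it is given by an ideal of $\Lie P$. The quotient of $\operatorname{ad}E_P$ by this kernel carries a connection. Since $\Omega_A$ is trivial, this quotient is semistable of slope zero. Therefore every quotient of $\operatorname{ad}E_P$ has non-negative degree.

Let $U$ be the unipotent radical of $P$. The adjoint bundle of $E_P/U$ has degree zero, so it is semistable. By \cite{RR}, every irreducible representation of $P$ gives a semistable bundle. Its slope is the weight of a fixed rational central cocharacter of $P/U$. Lift a positive multiple of this cocharacter to $\lambda\colon\G_m\to P$.

Suppose that an irreducible summand of $\Lie U/[\Lie U,\Lie U]$ had negative weight. Its extension by $\Lie(P/U)$ would give a quotient of $\operatorname{ad}E_P$ of negative degree. So all weights of $\lambda$ on $\Lie P$ are non-negative. Thus $P=P_+\rtimes P_0$, where $P_0$ centralizes $\lambda$ and $P_+$ is unipotent with positive weights. For every representation of $P$, the weight filtration induces the Harder--Narasimhan filtration of the associated bundle.

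{\bf Step 4.} Embed $\mathcal H$ in a representation of $G$. Then $\varphi$ is a section of the associated bundle, so it takes values in the part of non-negative weight. Hence $\varphi_0=\lim_{t\to0}\lambda(t)\varphi$ exists in $\mathcal H$.

Let $O$ be the closure of the image of $\varphi_0$. A proper closed $P_0$-stable subset of $O$ is cut out by a representation of weight zero. So its inverse image lies over the zeros of a non-zero section of a semistable bundle of slope zero. These zeros have codimension at least two. In particular $O$ has no non-constant invariant rational function. By Rosenlicht's theorem it has a dense orbit $P_0h_0$, and $\varphi_0$ takes values in this orbit over a big open subset.

Let $\Gamma\subset P_0$ be the stabilizer of $h_0$. By Step 2, its identity component is a torus. We have reduced the structure group to $P_+\rtimes\Gamma$, in such a way that $\varphi$ takes values in
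\[
\mathcal H_+=\{h\mid\lim_{t\to0}\lambda(t)h=h_0\}.
\]

The orbit $P_+h_0\simeq\Lie P_+$ is closed in $\mathcal H_+$. Since $\Gamma$ is reductive, this isomorphism extends to a $\Gamma$-equivariant map $\beta\colon\mathcal H_+\to\Lie P_+$. For $h\in\mathcal H_+$, consider the polynomial map $u\mapsto\beta(uh)$ on $P_+$. Its leading part for the weights of $\lambda$ is the isomorphism $u\mapsto\beta(uh_0)$. So it is an isomorphism. Therefore $\{\beta\circ\varphi=0\}$ is a reduction of the structure group to $\Gamma$.

By purity, a further isogeny reduces the structure group of $Y$ to a maximal torus of $\Aut^0(F)$. This torus is conjugate to the torus of $F$. The torus bundle extends to $A$, and so does the isomorphism of principal bundles, by Hartogs' theorem.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:yos1} to the model of Lemma \ref{lem:qfac}. Let $X_1$ be the normalization of $X$ in the resulting cover. It has rational singularities, so the Albanese morphism factors through $X_1\to A_1$. The general fiber is of Fano type, and an iterate of $f$ acts on $X_1$ and on $A_1$.

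By Proposition \ref{prop:trivial}, $X_1\to A_1$ is a fiber bundle. Let $F_1$ be its fiber. Since $\pi_2(A_1)=0$, we have an exact sequence
\[
1\to\pi_1(F_1^\circ)\to\pi_1(X_1^\circ)\to\pi_1(A_1)\to1.
\]
The first group is finite by \cite{Bra}. So $\Pi=\pi_1(X^\circ)$ is virtually abelian.

Let $\Pi^j$ be the subgroup generated by the $j$-th powers. It is normal of finite index, and it is preserved by every endomorphism of $\Pi$. The open set $X^\circ\cap f^{-1}(X^\circ)$ is big, so $f$ induces an endomorphism of $\Pi$. Hence $f$ lifts to the quasi-\'etale Galois cover $Y\to X$ defined by $\Pi^j$.

For sufficiently divisible $j$, the group $\Pi^j$ is torsion-free and contained in $\pi_1(X_1^\circ)$. The Stein factorization $\pi\colon Y\to A$ of $Y\to A_1$ is then a fiber bundle over an abelian variety. Its fiber $F$ is of Fano type, and $F^\circ$ is simply connected. Since $\pi$ is the Albanese morphism, $f_Y$ descends to an endomorphism $g$. Both maps are int-amplified.

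Apply Proposition \ref{prop:fano} to the fiber over a fixed point of $g$. It shows that $F$ is toric. By Proposition \ref{prop:torus}, $\pi$ becomes a toric bundle after an isogeny. Replacing $j$ by a suitable multiple replaces $Y$ by a base change which factors through this isogeny. This gives the diagram.

{\bf (1)} If $X$ is of Fano type, then so is $Y$. Hence $A$ is a point.

{\bf (2)} If $X$ is smooth, then $h$ is \'etale by purity. A smooth rationally connected projective variety is simply connected. In that case $Y=X$ and $A$ is a point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surf}]
If the surface is klt, then Theorem \ref{thm:main} gives (1), (2) or (3), according to the dimension of $A$.

Otherwise the main theorem of \cite{Nak1} applies. It gives a quasi-\'etale Galois cover which is smooth, toric, or a projective cone over an elliptic curve. In the first two cases the quotient would be klt. So we are in case (4).
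\end{proof}

\section{Examples}\label{sec:ex}

\begin{prop}
In Theorem \ref{thm:main}, neither the cover nor the klt assumption can be omitted, and the toric bundle need not be flat.
\end{prop}
\begin{proof}
Let $G\simeq(\Z/3)^2$ act on $\P^2$, generated by the cyclic permutation of the coordinates and by $\operatorname{diag}(1,\zeta,\zeta^2)$, where $\zeta$ is a primitive cube root of unity. The fourth power map commutes with $G$, so it descends to $\P^2/G$. This klt surface has Picard number one and four singular points. So it is not toric.

Next, let $L$ be a symmetric ample line bundle on an abelian variety $A$ of positive dimension. The isomorphism $[2]^*L\simeq L^4$ and the fiberwise fourth power map give a $4$-polarized endomorphism of $\P(\O\oplus L)$. This toric bundle does not become flat after any isogeny.

The endomorphism descends to the projective cone over $(A,L)$, which is not of klt type. Toric bundles over abelian varieties are of klt type, and so are their quasi-\'etale quotients. So the cone has no cover as in Theorem \ref{thm:main}.
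\end{proof}

\end{document}
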